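\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\usepackage[letterpaper,margin=2.45cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}{{\bf Proof:}}{\hfill$\square$\vskip.5cm}
\newenvironment{proofof}{}{\hfill$\square$\vskip.5cm}

\title{Asymptotic Spectral Gap Identity for Block Shuffles\\ on Large Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Caputo conjectured that the block shuffle on a weighted hypergraph has the same spectral gap as a single particle.
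We prove that the ratio of the two gaps tends to $1$ as the number $n$ of vertices grows, uniformly over all hypergraphs and all weights.
For large $n$ we prove exact equality whenever no hyperedge has more than $n^{1/75}$ vertices.

\vspace{8pt}
\noindent
{\small \bf Keywords:} block shuffle, interchange process, Aldous--Caputo conjecture, ordering of energy levels, spin waves, spectral gap.
\vskip .2 cm
\noindent
{\small \bf MSC numbers:} 60J27, 60K35, 20C30.
\end{abstract}

\section{Introduction}

This article concerns the hypergraph version of Aldous's spectral gap conjecture.
We prove it asymptotically for all hypergraphs, and exactly for large hypergraphs whose hyperedges are not too large.

The conjecture says the following.
Place $n$ labelled particles on $n$ vertices, one on each, and give every set $B$ of vertices a weight $w_B\geq 0$.
At rate $w_B$, rearrange the particles in $B$ uniformly at random.
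This Markov chain on the symmetric group is the {\em block shuffle}.
Each particle performs a random walk, and the spectral gap of the shuffle is at most the gap $\gamma$ of this walk.
Caputo conjectured that the two gaps are always equal.

We show that the gap of the shuffle is at least $(1-6\log\log n/\log n)\gamma$ once $n$ exceeds an absolute constant.
If, in addition, the sets of positive weight have at most $n^{1/75}$ elements, then the gap is exactly $\gamma$.
Nothing else is assumed about the weights or about the way the sets intersect.
We do not prove the whole conjecture: exact equality remains open for small $n$, and for larger sets.

\subsection*{Discussion}

When only pairs carry weight, the block shuffle is the interchange process, and the conjecture is that of Aldous.
Caputo, Liggett and Richthammer proved it \cite{CLR} by removing one vertex at a time with their octopus inequality.
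The hypergraph conjecture is recorded in \cite{Cesi,BC}; see \cite{LP} for a recent account.
It is known when $w_B$ depends only on $|B|$ \cite{BC}.
Alon, Kozma and Puder \cite{AKP} extended the octopus inequality, and obtained the conjecture for several families with special intersection patterns.
To our knowledge it has been open even for general systems of triples.
For arbitrary weights on sets of size at most $r$, comparison with \cite{CLR} gives only the lower bound $\gamma/(r-1)$.

We follow the plan by which Nachtergaele, Spitzer and Starr \cite{NSS} ordered the energy levels of the Heisenberg ferromagnet on large boxes.
They first reduce the problem to states with few spin deviations.
They then show that such a state, if its energy is low, is spread out, so that it is well approximated by a state of a Bose gas.
For the Bose gas the ordering is easy.

Both steps need new proofs on a hypergraph.
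In place of the induction on vertices in \cite{NSS}, we use a concentration inequality for products of block averages.
In place of their Sobolev inequalities we use positivity.
A low energy state need not be spread over the hypergraph at all.
But if its energy is below $\gamma$ by a small margin, then its particles are spread out {\em relative to each other}, and this is all that the Bose approximation needs.

Several other ideas are borrowed.
The relevant Bose gas is the binomial splitting process, whose gap is known to be $\gamma$ \cite{QS,BC}.
It is dual to the averaging process \cite{AL}.
We compare the shuffle with it by versions of Liggett's inequality for positive definite functions \cite[Chapter VIII]{Liggett}.
The differential inequality for the pair density is from Correggi, Giuliani and Seiringer \cite{CGS}.
Our use of entropy to control a long product of pair averages is in the spirit of Morris \cite{Morris}.
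For the exact result we also use a comparison inequality of Hermon, Kozma and Salez \cite{HKS}, which builds on \cite{AK,HS}.
The asymptotic result does not use the octopus inequality.

\section{Set-up and Statement of the main results}

Let $V=\{1,\dots,n\}$. A {\em block} is a set $B\subseteq V$ with $|B|\geq2$, and we write $b=|B|$.
A weighted hypergraph is a family of weights $w_B\geq0$ on the blocks.
It has {\em rank at most $r$} if $w_B=0$ whenever $b>r$.
Let $S_B\subseteq S_n$ be the group of permutations fixing every point outside $B$, and let $\tau_{xy}$ be the transposition of $x$ and $y$.
In the group algebra $\R[S_n]$, define
$$
J_B\, =\, \frac{1}{b!}\sum_{\sigma\in S_B}\sigma\, ,\qquad H\, =\, \sum_B w_B(1-J_B)\, .
$$
All our representations are real and orthogonal, so $J_B$ is an orthogonal projection and $H\geq0$.
Inequalities between operators or matrices are in the sense of quadratic forms, unless we say ``entrywise.''
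In the regular representation, $-H$ generates the block shuffle.

On $\ell^2(V)$ the projection $J_B$ averages a function over $B$. We call this matrix $M_B$, and put
$$
P_B=1-M_B\, ,\qquad L=\sum_Bw_BP_B\, ,\qquad p_t=e^{-tL}\, .
$$
Thus $-L$ generates the walk of one particle.
Let $\Pi$ be the projection onto the constants, and let $\gamma$ be the least eigenvalue of $L$ on $\ker\Pi$.

\begin{definition}
The irreducible representation of $S_n$ labelled by the partition $(\rho_1,\rho_2,\dots)$ has {\em level} $n-\rho_1$.
For $0\leq k\leq n-1$, let $\E_k$ be the least eigenvalue of $H$ in the representations of level $k$.
\end{definition}
The level plays the role of the number of spin deviations in \cite{NSS}.
We have $\E_0=0$ and $\E_1=\gamma$, and the gap of the shuffle is $\gap(H)=\min_{k\geq1}\E_k$.
So Caputo's conjecture is an ordering of energy levels: $\E_k\geq\E_1$ for all $k\geq2$.

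For a symmetric matrix $g$, put
$$
I(g)\, =\, \sum_{x<y}g_{xy}(1-\tau_{xy})\, .
$$
We let $S_n$ act on $\ell^2(V^k)=\ell^2(V)^{\otimes k}$ in all factors at once.
We write $g^{(i)}$ for $g$ acting in the $i$th factor alone.
The following standard facts are checked in Appendix \ref{app:rep}.
\begin{lemma}
\label{lem:rep}
(1) If $g_{xy}\geq 1/(2n)$ for all $x\neq y$, then $I(g)\geq k/4$ in every representation of level $k$.\\[2pt]
(2) For $1\leq k\leq n-1$ there is a unit vector $f\in\ell^2(V^k)$ with $Hf=\E_kf$, which vanishes whenever two coordinates agree, and whose sum over any one coordinate is zero.
\end{lemma}

\begin{theorem}[Main Result, all hypergraphs]
\label{thm:all}
There is an absolute constant $n_0$ such that every weighted hypergraph on $n\geq n_0$ vertices satisfies
$$
\Big(1-\frac{6\log\log n}{\log n}\Big)\gamma\, \leq\, \gap(H)\, \leq\, \gamma\, .
$$
\end{theorem}

\begin{theorem}[Main Result, exact form]
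\label{thm:exact}
There is an absolute constant $n_0$ such that, for $n\geq n_0$ and $2\leq r\leq n^{1/75}$, every weighted hypergraph of rank at most $r$ satisfies
$$
\E_k\, \geq\, (1+r^{-2})\,\gamma\qquad\text{for all $k\geq2$.}
$$
In particular, $\gap(H)=\gamma$.
\end{theorem}
So, for each fixed rank, the conjecture holds for all but finitely many $n$.

\begin{corollary}
There is an absolute constant $c>0$ such that $\gap(H)\geq c\gamma$ for every weighted hypergraph.
\end{corollary}
\begin{proof}
For $x,y\in B$ we have $1-\tau_{xy}\leq2(1-J_B)$. Hence, in rank at most $r$,
\begin{equation}
\label{eq:clique}
I(-L)\, =\, \sum_B\frac{w_B}{b}\sum_{\{x,y\}\subseteq B}(1-\tau_{xy})\, \leq\, (r-1)H\, .
\end{equation}
By \cite{CLR}, the interchange operator $I(-L)$ has gap $\gamma$.
Use this for $n<n_0$, and Theorem \ref{thm:all} for $n\geq n_0$, with $n_0$ so large that the factor there is at least $1/2$.
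\end{proof}

\begin{remark}
The margin in Theorem \ref{thm:exact} has to shrink as the rank grows.
Let $n\geq r\geq4$ be even. Split $V$ into pairs of very large weight, and give equal weights to all unions of $r/2$ pairs, with total weight $w$ through each pair.
Then $\gamma=w(1-\frac2r)/(1-\frac2n)$.
The centered indicator of the pairing is a vector of level $2$ in $\ell^2(V^2)$, with Rayleigh quotient $w(1-\frac1{r-1})/(1-\frac1{n-1})$.
Hence $\E_2/\gamma\leq r(n-1)/[(r-1)n]$.
\end{remark}

\subsection{Outline for the rest of the paper}

Section \ref{sec:steps} states the two key steps, and Section \ref{sec:cond} deduces the theorems from them.
The first step is proved in Section \ref{sec:I}.
The second is proved in four parts.
Sections \ref{sec:A} and \ref{sec:B} treat all hypergraphs, and complete the proof of Theorem \ref{thm:all}.
Sections \ref{sec:C} and \ref{sec:D} give the sharper bounds needed for Theorem \ref{thm:exact}.
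Elementary and known facts are in the appendices.

\section{The two key steps of the proof}
\label{sec:steps}

Both theorems are trivial if $\gamma=0$. So from now on we rescale the weights to have
$$
\gamma=1\, .
$$
The letters $c$ and $C$ denote positive absolute constants.

Given a finite sequence of blocks $B_1,\dots,B_m$, we write $J_s=J_{B_s}$, $M_s=M_{B_s}$, and
\begin{equation}
\label{eq:QR}
Q=J_m\cdots J_1\, ,\qquad R=M_m\cdots M_1\, ,\qquad g_m=1\, ,\qquad g_{s-1}=M_sg_sM_s\, .
\end{equation}
The matrices $g_s$ are positive semi-definite and doubly stochastic, and $g_0=R^TR$.
Let $\Ex_t$ denote expectation when the sequence lists the rings, during $[0,t]$, of independent Poisson clocks of rates $w_B$.
This law is invariant under reversal of the sequence. Also $\Ex_tQ=e^{-tH}$ and $\Ex_tR=p_t$.

We identify $\ell^2(V^2)$ with the $n\times n$ matrices, with the Hilbert--Schmidt inner product and norm.
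Then $\sigma\in S_n$ acts by $g\mapsto\sigma g\sigma^T$.
The Hamiltonian for two particles of the Bose gas is
$$
K_0g\, =\, \sum_Bw_B(g-M_BgM_B)\, .
$$
It satisfies $e^{-tK_0}g=\Ex_t[RgR^T]$.
The next lemma is proved in Appendix \ref{app:two}.
\begin{lemma}
\label{lem:two}
(a) The action of $J_B$ on $\ell^2(V^2)$ is
\begin{equation}
\label{eq:twirl}
J_Bg\, =\, M_BgM_B+\frac{\tr(P_Bg)}{b-1}\,P_B\, .
\end{equation}
In particular, for $x\neq y$,
\begin{equation}
\label{eq:off}
(J_Bg)_{xy}\, =\, (M_BgM_B)_{xy}-\frac{\tr(P_Bg)}{b(b-1)}\,\one\{x,y\in B\}\, .
\end{equation}
(b) The matrix $h_t=\Ex_t[RR^T]=\Ex_t[R^TR]$ is doubly stochastic, solves $\frac{d}{dt}h_t=-K_0h_t$, and satisfies
$$
p_{2t}\, \leq\, h_t\, \leq\, \Pi+e^{-t}(1-\Pi)\, .
$$
\end{lemma}

\subsection{Step I: Reduction to low levels}

The first proposition deals with all levels well above $\sqrt n$.
\begin{proposition}
\label{prop:high}
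For every hypergraph and every $k\geq1$, we have $\E_k\geq1-Cn(\log n)^2/k^2$.
\end{proposition}
One cannot expect more than $1$ on the right, since $H=1-J_V$ has $\E_k=1$ for all $k\geq1$.
In small rank, however, the energy grows with the level.
\begin{proposition}
\label{prop:HKS}
In rank at most $r$, we have $I(p_t)\leq rtH$ for all $t\geq0$. Consequently $k\leq4r\log(2n)\,\E_k$.
\end{proposition}
This is \cite[Proposition 3]{HKS} combined with (\ref{eq:clique}). We recall the short proof in Appendix \ref{app:octopus}.

\subsection{Step II: Analysis of low energy eigenvectors}

Fix $k\geq2$, write $E=\E_k$, and let $f$ be as in Lemma \ref{lem:rep}.
\begin{definition}
The {\em pair density} of $f$ is the symmetric matrix
$$
\varrho(x,y)\, =\, \sum_{i\neq j}\ \sum_{x_1,\dots,x_k}\one\{x_i=x,\ x_j=y\}\,f(x_1,\dots,x_k)^2\, .
$$
We also put $\kappa=\max_{\pi\in S_n}\sum_x\varrho(x,\pi x)$.
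\end{definition}
The diagonal of $\varrho$ vanishes, and its entries sum to $k(k-1)$.
By Birkhoff's theorem,
\begin{equation}
\label{eq:Birkhoff}
\langle\varrho,q\rangle\, \leq\, \kappa\qquad\text{for every doubly stochastic matrix $q$.}
\end{equation}
Both $\kappa$ and $\langle\varrho,h_1\rangle$ measure how much the particles are bound to one another.
The first of the next two propositions says that energy below that of the Bose gas requires binding.
The second says that such low energy excludes binding.
\begin{proposition}
\label{prop:Bose}
For every hypergraph, $e^{-E}\leq e^{-1}+2\big(\langle\varrho,h_1\rangle/k\big)^{1/2}$.
\end{proposition}
\begin{proposition}
\label{prop:spread}
For every hypergraph, $\langle\varrho,h_1\rangle/k\leq2(k/n)^{1-E}$.
\end{proposition}
In small rank there is a similar pair of statements, which remain useful slightly above $E=1$.
\begin{proposition}
\label{prop:free}
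If the rank is at most $r$ and $E\leq1+r^{-2}$, then $\sqrt\kappa\geq cr^{-2}$.
\end{proposition}
\begin{proposition}
\label{prop:power}
If the rank is at most $r$ and $E\leq1+r^{-2}$, then $\sqrt\kappa\leq Ckr^4n^{-3/32}$.
\end{proposition}

\section{Conditional Proof of the Main Theorems}
\label{sec:cond}

\begin{proofof}{\bf Proof of Theorem \ref{thm:all}:}
The upper bound holds because $\E_1=\gamma$.
For $k\geq n^{2/3}$, Proposition \ref{prop:high} gives $\E_k\geq1-Cn^{-1/3}(\log n)^2$, which suffices for large $n$.

Let $2\leq k\leq n^{2/3}$, and suppose that $\E_k=1-\delta$ with $\delta>0$.
Propositions \ref{prop:Bose} and \ref{prop:spread} give
$$
\delta\, \leq\, e^{\delta}-1\, \leq\, 2\sqrt2\,e\,(k/n)^{\delta/2}\, \leq\, 8n^{-\delta/6}\, .
$$
If $\delta>6\log\log n/\log n$, then the right side is at most $8/\log n$. This is impossible once $\log\log n\geq4/3$.
\end{proofof}

\begin{proofof}{\bf Proof of Theorem \ref{thm:exact}:}
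Suppose that $\E_k\leq1+r^{-2}$ for some $k\geq2$.
Then $\E_k\leq5/4$, and Proposition \ref{prop:HKS} gives $k\leq5r\log(2n)$.
Propositions \ref{prop:free} and \ref{prop:power} now imply
$$
n^{3/32}\, \leq\, Cr^7\log(2n)\, \leq\, Cn^{7/75}\log(2n)\, .
$$
Since $7/75<3/32$, this fails for all large $n$.
\end{proofof}

\section{Proof of Key Step I: Concentration for products of averages}
\label{sec:I}

We show that a product $Q$ which mixes one particle has very small norm at high levels.
This holds for every sequence of blocks.

\begin{lemma}
\label{lem:conc}
For every finite sequence of blocks and every $\theta\in[0,1/4]$, in any representation,
$$
Q\,e^{\theta I(R^TR)}\,Q^T\, \leq\, e^{8\theta^2n\log n}\, .
$$
\end{lemma}
\begin{proof}
The powers of $\prod_{\{x,y\}\subseteq B}J_{\{x,y\}}$ converge to $J_B$.
So, by continuity, we may assume that every block in the sequence is a pair.

Fix $s$. Write $B_s=\{x,x'\}$, $\tau=\tau_{xx'}$, $J=J_s=(1+\tau)/2$ and $g=g_s$, and put
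$$
a_s=\sum_y|g_{xy}-g_{x'y}|\, ,\qquad X=\theta I(g)\, ,\qquad X_\pm=\tfrac12(X\pm\tau X\tau)\, .
$$
Then $X_+=\theta I(\bar g)$ for the doubly stochastic matrix $\bar g=(g+\tau g\tau)/2$, which agrees with $g_{s-1}$ outside $B_s\times B_s$.
So $X_+$ commutes with $\tau$, and differs from $\theta I(g_{s-1})$ by a multiple of $1-\tau$. Hence
\begin{equation}
\label{eq:even}
e^{X_+/2}Je^{X_+/2}\, =\, Je^{\theta I(g_{s-1})}J\, .
\end{equation}
The other part anticommutes with $\tau$, and equals
$$
X_-\, =\, \frac\theta2\sum_{y\neq x,x'}(g_{xy}-g_{x'y})(\tau_{x'y}-\tau_{xy})\, .
$$

We use the usual commutator expansion for spin systems \cite[Section 6.2]{BR}.
Suppose that $\sigma$ moves at most $p$ points. Since $\bar g$ is stochastic, $[X_+,\sigma]$ is a combination of permutations moving at most $p+1$ points, whose coefficients have absolute sum at most $2p\theta$.
So the $j$-fold commutator of $X_+$ with a transposition has norm at most $(2\theta)^j(j+1)!$.
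For $|u|\leq1/2$ it follows that
$$
\|e^{uX_+}X_-e^{-uX_+}\|\, \leq\, \theta a_s\sum_{j\geq0}(j+1)\theta^j\, \leq\, 2\theta a_s\, .
$$
Expand $D=e^{X_+/2}e^{-X}e^{X_+/2}$ in its Dyson series in $X_-$.
Up to sign, the $j$th term is the integral of a product of $j$ of these conjugates, over a simplex of volume $1/j!$.
The odd terms anticommute with $\tau$, so they vanish between two factors $J$. Therefore
$$
\|e^{-X/2}e^{X_+/2}J\|^2\, =\, \|JDJ\|\, \leq\, \cosh(2\theta a_s)\, \leq\, e^{2\theta^2a_s^2}\, .
$$
Together with (\ref{eq:even}), this says that
$$
J_s\,e^{\theta I(g_{s-1})}J_s\, \leq\, e^{2\theta^2a_s^2}\,e^{\theta I(g_s)}\, .
$$
We apply this for $s=1,\dots,m$. As $I(g_m)=0$, it remains to show that $\sum_sa_s^2\leq4n\log n$.

For a doubly stochastic matrix $g$, the entropy $S(g)=-\sum_{x,y}g_{xy}\log g_{xy}$ lies in $[0,n\log n]$.
The difference $S(M_sg_s)-S(g_s)$ is the sum of the relative entropies of the rows $x$ and $x'$ of $g_s$ with respect to their average.
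By Pinsker's inequality it is at least $a_s^2/4$.
By concavity, $S(M_sg_sM_s)\geq S(M_sg_s)$.
So $a_s^2\leq4[S(g_{s-1})-S(g_s)]$, and the sum telescopes.
\end{proof}

\begin{proofof}{\bf Proof of Proposition \ref{prop:high}:}
Work in a representation of level $k$ in which $\E_k$ is attained. Put
$$
\theta=\frac{k}{64\,n\log n}\, ,\qquad t=\frac{k^2}{1024\,n\log n}\, .
$$
The matrix $R^TR-\Pi$ is positive semi-definite, so its entries are bounded in absolute value by its trace.
By Lemma \ref{lem:two}(b) and Markov's inequality, this trace exceeds $1/(2n)$ with probability at most $2n^2e^{-t}$.
Otherwise all entries of $R^TR$ are at least $1/(2n)$, and Lemmas \ref{lem:rep} and \ref{lem:conc} give
$$
\|Q\|^2\, \leq\, \exp\big(8\theta^2n\log n-\theta k/4\big)\, =\, e^{-2t}\, .
$$
Since $\|Q\|\leq1$ always, we get $e^{-t\E_k}=\|\Ex_tQ\|\leq3n^2e^{-t}$. So $\E_k\geq1-t^{-1}\log(3n^2)$.
\end{proofof}

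\section{Proof of Key Step II -- Part A: Bose gas approximation}
\label{sec:A}

For a symmetric matrix $g$, define functions on the $k$-tuples of distinct vertices by
$$
U_i(g)\, =\, \sum_{j\neq i}g_{x_ix_j}\, ,\qquad U(g)\, =\, \sum_{i=1}^kU_i(g)\, .
$$
We also regard them as multiplication operators. Then $\langle f,U(g)f\rangle=\langle\varrho,g\rangle$.
Write $Q^{[k]}$ for the action of $Q$ on $\ell^2(V^k)$.
The next lemma bounds the error made when one particle ignores the exclusion rule.

\begin{lemma}
\label{lem:decouple}
Let $\varphi\in\ell^2(V^k)$ vanish whenever two coordinates agree. For every finite sequence of blocks,
$$
\big\|(Q^{[k]}-R\otimes Q^{[k-1]})\varphi\big\|^2\, \leq\, \langle\varphi,U_1(R^TR)\varphi\rangle\, .
$$
\end{lemma}
\begin{proof}
Let $J_s$ act on all $k$ factors, and let $J_s'$ be its action on the last $k-1$. Put
$$
\varphi_s=J_s\cdots J_1\varphi\, ,\qquad d_s=\varphi_s-(M_s\otimes J_s')\cdots(M_1\otimes J'_1)\varphi\, .
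$$
Fix $s$, and write $B=B_s$ and $P=P_B$.
Multiplication by an element of $S_B$ changes neither $M_s$ nor $J_s'$. So
$$
(M_s\otimes1)J_s\, =\, M_s\otimes J_s'\, =\, (1\otimes J_s')J_s\, .
$$
The first identity gives
$$
d_s\, =\, P^{(1)}\varphi_s+(M_s\otimes J_s')d_{s-1}\, .
$$
By the second identity, $1\otimes J_s'$ annihilates the first summand. It fixes the second summand, and it commutes with $g_s^{(1)}$.
Hence there is no cross term in $\langle d_s,g_s^{(1)}d_s\rangle$.
Since $g_{s-1}\otimes J_s'\leq g_{s-1}^{(1)}$, we obtain
\begin{equation}
\label{eq:rec}
\langle d_s,g_s^{(1)}d_s\rangle\, \leq\, \langle d_{s-1},g_{s-1}^{(1)}d_{s-1}\rangle+\langle\varphi_s,(Pg_sP)^{(1)}\varphi_s\rangle\, .
\end{equation}

The vector $\varphi_s$ is $S_B$-invariant. So, by (\ref{eq:twirl}), we may replace $Pg_sP$ in the last term by $\frac{\tr(Pg_s)}{b-1}P$.
Fix distinct $x_2,\dots,x_k$, of which $\ell$ lie in $B$.
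As a function of $x_1\in B$, the vector $\varphi_s$ vanishes at those $\ell$ points and is constant on the others.
Thus $P$ retains the fraction $\ell/b$ of its squared norm on $B$. It follows that
\begin{align*}
\langle\varphi_s,(Pg_sP)^{(1)}\varphi_s\rangle\,
&=\, \frac{\tr(Pg_s)}{b(b-1)}\,\langle\varphi_s,U_1(\one_{B\times B})\varphi_s\rangle\\
&=\, \langle\varphi_s,U_1(g_{s-1})\varphi_s\rangle-\langle\varphi_s,U_1(g_s)\varphi_s\rangle\, ,
\end{align*}
where the second line uses (\ref{eq:off}) and the invariance of $\varphi_s$ once more.
The function $U_1(g_{s-1})$ is nonnegative and $S_B$-invariant. So it commutes with $J_s$, and
$$
\langle\varphi_s,U_1(g_{s-1})\varphi_s\rangle\, \leq\, \langle\varphi_{s-1},U_1(g_{s-1})\varphi_{s-1}\rangle\, .
$$
With (\ref{eq:rec}), this shows that $\langle d_s,g_s^{(1)}d_s\rangle+\langle\varphi_s,U_1(g_s)\varphi_s\rangle$ is non-increasing in $s$.
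Its values at $s=m$ and $s=0$ are the two sides of the claimed inequality.
\end{proof}

\begin{proofof}{\bf Proof of Proposition \ref{prop:Bose}:}
Put $\nu_i=\langle f,U_i(h_1)f\rangle$ and $\nu=\langle\varrho,h_1\rangle/k$.
Then $\nu$ is the average of the $\nu_i$. After permuting the coordinates, we may assume that $\nu_1+\nu_2\leq2\nu$.

Apply Lemma \ref{lem:decouple} to $f$. Then apply it to $f(x_1,\cdot)$ for each $x_1$, using that $R^{(1)}$ is a contraction.
Taking expectations at time $1$, we get
$$
e^{-E}\, =\, \Ex_1\langle f,Q^{[k]}f\rangle\, \leq\, \Ex_1\langle f,(R\otimes R\otimes Q^{[k-2]})f\rangle+\sqrt{\nu_1}+\sqrt{\nu_2}\, .
$$
The last two terms add up to at most $2\sqrt\nu$.
In the first term, move the second factor $R$ to the other side of the inner product. By Cauchy--Schwarz, that term is at most
$$
\Ex_1\big[\|R^{(1)}f\|\,\|(R^T)^{(2)}f\|\big]\, \leq\, \langle f,h_1^{(1)}f\rangle^{1/2}\langle f,h_1^{(2)}f\rangle^{1/2}\, \leq\, e^{-1}\, .
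$$
Here we used Lemma \ref{lem:two}(b) and $\Pi^{(1)}f=\Pi^{(2)}f=0$.
\end{proofof}

\section{Proof of Key Step II -- Part B: Low energy states are spread out}
\label{sec:B}

\begin{proofof}{\bf Proof of Proposition \ref{prop:spread}:}
We work on the $k$-tuples of distinct vertices, where $J_B$ and $e^{-tH}$ are symmetric stochastic matrices.
If $g$ is positive semi-definite, then (\ref{eq:off}) gives the pointwise inequality $J_B[U(g)]\leq U(M_BgM_B)$.
Iterating, $Q[U(g)]\leq U(RgR^T)$. Taking expectations,
$$
e^{-tH}[U(g)]\, \leq\, U(e^{-tK_0}g)\, .
$$
Let $u=U(h_1)/k$, which is a nonnegative function.
At a tuple which occupies the set $A$, Lemma \ref{lem:two}(b) gives
$$
e^{-2tH}[u]\, \leq\, \frac1k\,U(h_{1+2t})\, \leq\, \frac1k\,\langle\one_A,h_{1+2t}\one_A\rangle\, \leq\, \frac kn+e^{-2t}\, .
$$
So the matrix $e^{-2tH}\operatorname{diag}(u)$ has nonnegative entries and row sums at most $k/n+e^{-2t}$.
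Its spectral radius equals the norm of the symmetric matrix $\sqrt u\,e^{-2tH}\sqrt u$, which is $\|\sqrt u\,e^{-tH}\|^2$.
Since $f=e^{tE}e^{-tH}f$, we conclude that
$$
\langle\varrho,h_1\rangle/k\, =\, \|\sqrt u\,f\|^2\, \leq\, e^{2tE}\big(k/n+e^{-2t}\big)\, .
$$
Choose $t$ so that $e^{-2t}=k/n$.
\end{proofof}

This completes the proof of Theorem \ref{thm:all}.

\section{Proof of Key Step II -- Part C: Trace bound and free spin waves}
\label{sec:C}

In this section and the next, the rank is at most $r$ and $E\leq1+r^{-2}\leq5/4$.
We now compare with the ideal Bose gas of \cite{NSS}, whose Hamiltonian is $H_0=\sum_iL^{(i)}$.
It satisfies $H_0\geq k$ on vectors whose sum over each coordinate is zero.

Let $F(x,y)=\sqrt{\varrho(x,y)}$, so that $\|F\|\leq k$.
\begin{lemma}
\label{lem:sub}
Entrywise, $HF\leq EF$ and $H\varrho\leq2E\varrho$.
\end{lemma}
\begin{proof}
All these matrices vanish on the diagonal.
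For $x\neq y$, let $\chi$ be the indicator that both $x$ and $y$ are occupied, so that $F(x,y)=\|\chi f\|$.
For each permutation $\sigma$ we have $\langle\chi f,\sigma f\rangle\leq F(x,y)\,(\sigma F)(x,y)$. Therefore
$$
EF(x,y)^2\, =\, \langle\chi f,Hf\rangle\, \geq\, F(x,y)\,(HF)(x,y)\, .
$$
This proves the first claim where $F>0$. Where $F=0$, clearly $HF\leq0$.
The second claim follows from $\alpha^2-\beta^2\leq2\alpha(\alpha-\beta)$.
\end{proof}

Let $m_B=\sum_{x,y\in B}\varrho(x,y)$.
The next lemma controls the weight of collisions, as the discrete trace theorem does in \cite{NSS}.
\begin{lemma}
\label{lem:trace}
For $s=1/(5r)$, we have $\sum_Bw_Bm_B\tr(P_Bp_{2s})\leq10r^3\kappa$.
\end{lemma}
\begin{proof}
By (\ref{eq:off}), Lemma \ref{lem:sub} and (\ref{eq:Birkhoff}),
$$
\sum_Bw_Bm_B\,\frac{\tr(P_Bh_t)}{b(b-1)}\, =\, \langle\varrho,(H-K_0)h_t\rangle\, \leq\, 2E\kappa+\frac{d}{dt}\langle\varrho,h_t\rangle\, .
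$$
For $t\leq s$ we have $h_t\geq p_{2t}\geq p_{2s}$.
Integrating over $[0,s]$ bounds the sum in the lemma by $r^2s^{-1}(2Es+1)\kappa\leq10r^3\kappa$.
\end{proof}

\begin{proofof}{\bf Proof of Proposition \ref{prop:free}:}
We may assume that $\kappa\leq1/4$. Let $s=1/(5r)$ and $\widetilde f=p_s^{\otimes k}f$.
We show that $\widetilde f$ would be an approximate eigenvector of $H_0$ if $\kappa$ were very small.

\smallskip
\noindent\underline{The norm of $\widetilde f$:}
The operators $\sum_i(1-\tau_{xy}^{(i)})$ and $1-\tau_{xy}$ preserve the number of coordinates in $\{x,y\}$, and they agree when this number is at most $1$.
On the part of $f$ where it is $2$, the quadratic form of the first operator equals $2\varrho(x,y)$, and that of the second is nonnegative.
Multiply by $p_s(x,y)$ and sum over $x<y$. By Proposition \ref{prop:HKS} and (\ref{eq:Birkhoff}),
$$
1-\langle f,\widetilde f\rangle\, \leq\, \sum_i\langle f,(1-p_s^{(i)})f\rangle\, \leq\, \langle f,I(p_s)f\rangle+\langle\varrho,p_s\rangle\, \leq\, rsE+\kappa\, \leq\, \frac12\, .
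$$
So $\|\widetilde f\|\geq1/2$. The sum of $\widetilde f$ over each coordinate is zero, and hence
\begin{equation}
\label{eq:lower}
\|(H_0-E)\widetilde f\|\, \geq\, (k-E)/2\, \geq\, 3k/16\, .
\end{equation}

\noindent\underline{The residual:}
Let $N_B=\sum_iP_B^{(i)}$ and $Z_B=N_B-1+J_B$. Then $(H_0-E)f=\sum_Bw_BZ_Bf$.
The operator $Z_B$ commutes with each $P_B^{(i)}$.
It vanishes where $N_B\leq1$, since $J_B=1$ where $N_B=0$, and $J_B=0$ where $N_B=1$.
Elsewhere $0\leq Z_B\leq N_B\leq2\binom{N_B}2$.
As $\binom{N_B}{2}=\sum_{i<j}P_B^{(i)}P_B^{(j)}$, we can write $Z_Bf=\sum_{i<j}v_B^{ij}$, where $v_B^{ij}$ is in the range of $P_B^{(i)}P_B^{(j)}$ and
$$
\sum_{i<j}\|v_B^{ij}\|^2\, \leq\, 4\sum_{i<j}\|P_B^{(i)}P_B^{(j)}f\|^2\, \leq\, 2m_B\, .
$$
Fix $i<j$ and drop these indices from $v_B^{ij}$. Discarding the contractions $p_s$ in the other factors, we find
\begin{align*}
\Big\|p_s^{\otimes k}\sum_Bw_Bv_B\Big\|^2\,
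&\leq\, \sum_{B,B'}w_Bw_{B'}\|v_B\|\,\|v_{B'}\|\,\tr(P_Bp_{2s}P_{B'}p_{2s})\\
&\leq\, \sum_Bw_B\|v_B\|^2\tr(P_Bp_{2s}Lp_{2s})\, \leq\, \frac1s\sum_Bw_B\|v_B\|^2\tr(P_Bp_{2s})\, .
\end{align*}
In the first line we bounded the operator norm of $P_Bp_{2s}P_{B'}$ by its Hilbert--Schmidt norm.
In the second we used the symmetry in $B$ and $B'$, and then $Lp_{2s}\leq1/s$.
Since $H_0$ commutes with $p_s^{\otimes k}$, Cauchy--Schwarz over the pairs $i<j$ and Lemma \ref{lem:trace} give
$$
\|(H_0-E)\widetilde f\|^2\, \leq\, \binom k2\cdot\frac2s\cdot10r^3\kappa\, \leq\, 50k^2r^4\kappa\, .
$$
Comparison with (\ref{eq:lower}) proves the proposition.
\end{proofof}

\section{Proof of Key Step II -- Part D: A power law bound on binding}
\label{sec:D}

The last term in (\ref{eq:off}) allows us to compare two particles with a dynamics slightly faster than $K_0$. Define
$$
K_1g=Lg+gL\, ,\qquad Wg=\sum_Bw_BP_BgP_B\, ,
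$$
so that $K_0=K_1-W$. Put $\epsilon=2r^{-2}$. Then $\epsilon\leq1/2$ and $E\leq1+\epsilon/2$. Let
$$
K\, =\, (1-\epsilon)K_0+\epsilon K_1\, =\, K_0+\epsilon W\, .
$$
All these operators commute with the orthogonal projection $\Pi_2g=g-(1-\Pi)g(1-\Pi)$.
For symmetric $g$ we have
\begin{equation}
\label{eq:Pi2}
\|\Pi_2g\|^2\, \leq\, 2\|g\one\|^2/n\, .
\end{equation}

\begin{lemma}
\label{lem:K}
(a) The operator $-K$ generates a symmetric Markov chain on $V^2$, and $e^{-tK}$ preserves positive semi-definite matrices.\\[2pt]
(b) We have $H\leq K$ and $0\leq W\leq K$. On $\ker\Pi_2$ we have $K_1\geq2$, $K\geq1+\epsilon$ and $K-E\geq\frac\epsilon3K$.\\[2pt]
(c) If $g$ is positive semi-definite, then $(Kg)_{xy}\leq(Hg)_{xy}$ for all $x\neq y$.
\end{lemma}
\begin{proof}
Part (a) holds for $K_0$ and $K_1$, and passes to $K$ by the Lie product formula.

For (b), note that $J_B\geq M_B\otimes M_B$, so $H\leq K_0\leq K$.
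Also $0\leq W\leq\frac12K_1$, so $K\geq\frac{1+\epsilon}2K_1$.
The bound on $K_1$ holds because $\gamma=1$. Finally, $E/(1+\epsilon)\leq1-\epsilon/3$.

For (c), equation (\ref{eq:off}) gives
$$
(Hg-Kg)_{xy}\, =\, \sum_{B\ni x,y}w_B\Big[\frac{\tr(P_Bg)}{b(b-1)}-\epsilon\,(P_BgP_B)_{xy}\Big]\, .
$$
An off-diagonal entry of a positive semi-definite matrix is at most half of its trace. So every bracket is nonnegative.
\end{proof}

The next lemma says that $W$ has little effect on a matrix with flat rows, after smoothing.
\begin{lemma}
\label{lem:flat}
Suppose that $|g_{xy}|\leq\alpha_x/\sqrt n$ for all $x,y$, where $\sum_x\alpha_x^2\leq1$. Then $g(t)=p_tgp_t$ satisfies
$$
\langle g(t),Wg(t)\rangle\, \leq\, \frac{4r^2}{t\sqrt n}\qquad\text{for all $t>0$.}
$$
\end{lemma}
\begin{proof}
Let $\Psi_B=P_Bp_t$, and let $\psi_B(x)$ be the norm of its column $x$.
The left side equals $\sum_Bw_B\|\Psi_Bg\Psi_B^T\|^2$.
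Since $\psi_B(x)\leq\sum_{z\in B}p_t(z,x)$, we have $\sum_x\psi_B(x)\leq r$.
Also $\sum_Bw_B\Psi_B^T\Psi_B=Lp_{2t}\leq1/t$. As $\|g\|\leq1$, this gives
\begin{equation}
\label{eq:sums}
\sum_Bw_B\|g\Psi_B^T\|^2\, \leq\, \frac1t\, ,\qquad \sum_Bw_B\psi_B(x)^2\, \leq\, \frac1t\, .
\end{equation}
Put $\eta=r/\sqrt n$. For each $B$, write $g=g'+g''$, where $g'$ keeps the rows $x$ with $\psi_B(x)\leq\eta$. Then
$$
\|\Psi_Bg'\Psi_B^T\|^2\, \leq\, r\eta\,\|g\Psi_B^T\|^2\, .
$$
There are at most $r/\eta$ other rows, so
$$
\|\Psi_Bg''\Psi_B^T\|^2\, \leq\, \Big(\frac r{\sqrt n}\sum_{x:\,\psi_B(x)>\eta}\alpha_x\psi_B(x)\Big)^2\, \leq\, \frac{r^3}{n\eta}\sum_x\alpha_x^2\psi_B(x)^2\, .
$$
Both prefactors equal $r^2/\sqrt n$. Sum over $B$, using (\ref{eq:sums}).
\end{proof}

\begin{proofof}{\bf Proof of Proposition \ref{prop:power}:}
Let $\pi$ attain the maximum defining $\kappa$, and let $(e_x)$ be the standard basis of $\ell^2(V)$. Put
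$$
A\, =\, \kappa^{-1/2}\sum_xF(x,\pi x)\,(e_x+e_{\pi x})(e_x+e_{\pi x})^T\, .
$$
This matrix is positive semi-definite, its entries are nonnegative, and $\langle F,A\rangle=2\sqrt\kappa$.
It has the form $(1+\pi)\operatorname{diag}(a)(1+\pi)^T$ with $\|a\|=1$.
So $\|A\|\leq4$ and $\|A\one\|\leq4$, and (\ref{eq:Pi2}) gives $\|\Pi_2A\|\leq6/\sqrt n$.

Let $A'=A-\Pi_2A=(1-\Pi)A(1-\Pi)$, and define
$$
G\, =\, \int_0^\infty e^{-t(K-E)}A'\,dt\, .
$$
By Lemma \ref{lem:K}, the matrix $G$ is positive semi-definite, lies in $\ker\Pi_2$, and solves $(K-E)G=A'$.
Moreover $\|KG\|\leq12/\epsilon$, and so
\begin{equation}
\label{eq:G}
\|G\|+\langle G,WG\rangle^{1/2}\, \leq\, Cr^2\, .
\end{equation}
Write $G=G_+-G_-$ for the {\em entrywise} positive and negative parts, and put
$$
\delta\, =\, \max\{\|\Pi_2G_-\|\, ,\ 6/\sqrt n\}\, .
$$

\noindent\underline{Step 1: $\sqrt\kappa\leq Ckr\delta$.}
Since $-K$ is a Markov generator, $\langle G_-,KG_+\rangle\leq0$. Since also $\langle G_-,A\rangle\geq0$, we get
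$$
\langle G_-,(K-E)G_-\rangle\, \leq\, -\langle G_-,A'\rangle\, \leq\, \langle G_-,\Pi_2A\rangle\, \leq\, \delta^2\, .
$$
Lemma \ref{lem:K}(b) gives $K-E\geq\frac\epsilon3K-E\Pi_2$ and $1\leq K+\Pi_2$ on all of $\ell^2(V^2)$. Hence
\begin{equation}
\label{eq:Gminus}
\|G_-\|^2+\langle G_-,KG_-\rangle\, \leq\, Cr^2\delta^2\, .
\end{equation}
The matrix $F$ has nonnegative entries and zero diagonal. So Lemma \ref{lem:K}(c), followed by Lemma \ref{lem:sub}, gives
$$
\langle F,A'\rangle\, =\, \langle F,(K-E)G\rangle\, \leq\, \langle(H-E)F,G\rangle\, \leq\, \langle(E-H)F,G_-\rangle\, .
$$
We have $\|F\|\leq k$, $\langle F,HF\rangle\leq Ek^2$ and $0\leq H\leq K$.
By Cauchy--Schwarz and (\ref{eq:Gminus}), the right side is therefore at most $Ckr\delta$.
The left side is at least $2\sqrt\kappa-k\delta$. This completes Step 1.

\smallskip
\noindent\underline{Step 2: $\delta\leq Cr^3n^{-3/32}$.}
Choose a unit vector $\alpha$ with nonnegative entries such that $\langle\alpha,G_-\one\rangle=\|G_-\one\|$.
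Let $g_{xy}=\alpha_x\one\{G_{xy}<0\}/\sqrt n$.
By (\ref{eq:Pi2}), $\|\Pi_2G_-\|\leq\sqrt2\,|\langle g,G\rangle|$.

The equation for $G$ may be written as $(K_1-E)G=A'+(1-\epsilon)WG$.
Since $g(t)=e^{-tK_1}g$, it follows that for every $T>0$,
$$
\langle g,G\rangle\, =\, e^{ET}\langle g,e^{-TK_1}G\rangle+\int_0^Te^{Et}\,\big\langle g(t),A'+(1-\epsilon)WG\big\rangle\,dt\, .
$$
The first term is at most $Cr^2e^{-3T/4}$ in absolute value, by (\ref{eq:G}) and $K_1\geq2$ on $\ker\Pi_2$.
Next, $|g(t)_{xy}|\leq(p_t\alpha)_x/\sqrt n$, so that
$$
|\langle g(t),A'\rangle|\, \leq\, \|A\one\|/\sqrt n+\|\Pi_2A\|\, \leq\, 10/\sqrt n\, .
$$
Finally, Lemma \ref{lem:flat} and (\ref{eq:G}) give $|\langle g(t),WG\rangle|\leq Cr^3n^{-1/4}t^{-1/2}$.
As $E\leq5/4$, we obtain
$$
|\langle g,G\rangle|\, \leq\, Cr^3\big(e^{-3T/4}+n^{-1/4}e^{5T/4}\big)\, .
$$
For $T=\frac18\log n$, both terms in the parentheses equal $n^{-3/32}$.
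This completes Step 2, and the two steps together prove the proposition.
\end{proofof}

\bigskip
\appendix
\begin{center}
{\LARGE Appendices}
\end{center}

\section{Proof of the facts about representations}
\label{app:rep}

\begin{proofof}{\bf Proof of Lemma \ref{lem:rep}:}
In the representation $\rho$, the sum of all transpositions acts as the sum of the contents of the Young diagram \cite{DS}.
This number is at most $\sum_i\binom{\rho_i}2\leq n(\rho_1-1)/2$.
So $\sum_{x<y}(1-\tau_{xy})\geq nk/2$. Each summand is positive semi-definite, and (1) follows.

By Young's rule \cite[Section 2.11]{Sagan}, the permutation representation on $j$-tuples of distinct vertices contains exactly the irreducible representations of level at most $j$.
So $\E_k$ has an eigenvector $f$ supported on distinct $k$-tuples and lying in an irreducible subspace of level $k$.
Summation over one coordinate is an equivariant map into $\ell^2(V^{k-1})$.
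That space contains only levels below $k$, so the map annihilates $f$.
\end{proofof}

\section{Proof of the facts about two particles}
\label{app:two}

\begin{proofof}{\bf Proof of Lemma \ref{lem:two}:}
The group $S_B$ acts trivially on the range of $M_B$, and by its standard representation on the range of $P_B$.
The latter is nontrivial and absolutely irreducible, of dimension $b-1$. So (\ref{eq:twirl}) is Schur's lemma.
The off-diagonal entries of $P_B$ in $B\times B$ equal $-1/b$, which gives (\ref{eq:off}).

In (b), the two formulas for $h_t$ agree by reversal of the sequence, and the first shows that $h_t$ is $e^{-tK_0}$ applied to the identity matrix.
Every $R$ is doubly stochastic, and hence so is $h_t$.
Jensen's inequality gives $\Ex_t\|R\phi\|^2\geq\|p_t\phi\|^2$, which is the lower bound.
If $\Pi\phi=0$, then $\Pi R\phi=0$, and as in \cite{AL},
$$
\frac d{dt}\Ex_t\|R\phi\|^2\, =\, -\Ex_t\langle R\phi,LR\phi\rangle\, \leq\, -\Ex_t\|R\phi\|^2\, .
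$$
This gives the upper bound.
\end{proofof}

\section{Proof of Proposition \ref{prop:HKS}}
\label{app:octopus}

We follow \cite{HKS}. The octopus inequality \cite[Theorem 2.3]{CLR} states that, for a vertex $z$ and numbers $a_x\geq0$,
$$
\Big(\sum_{x\neq z}a_x\Big)\sum_{x\neq z}a_x(1-\tau_{xz})\, \geq\, \sum_{\substack{x<y\\ x,y\neq z}}a_xa_y(1-\tau_{xy})\, .
$$
Let $q$ be a symmetric stochastic matrix, and take $a_x=q_{zx}$.
Add $q_{zz}\sum_{x\neq z}q_{zx}(1-\tau_{xz})$ to both sides, and sum over $z$. The result is $2I(q)\geq I(q^2)$.
Hence $I(p_t)\leq2^jI(p_{t/2^j})$ for every $j$.
The right side converges to $tI(-L)$, which is at most $rtH$ by (\ref{eq:clique}).

For $t=\log(2n)$, every entry of $p_t$ is at least $1/n-e^{-t}=1/(2n)$.
So Lemma \ref{lem:rep} gives $k/4\leq rt\,\E_k$.
\hfill$\square$

\end{document}
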